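\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Pic}{\operatorname{Pic}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Supersingular K3 Pencils and Non-Liftable Calabi-Yau Threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every prime $5\le p\le 61$, and for $p=83$, we construct a smooth projective
Calabi-Yau threefold over $\overline{\F}_p$ that lifts neither to characteristic
zero nor to the Witt vectors of length two. The threefolds are birational to
cyclic quotients of a pencil of supersingular K3 surfaces. For $p=43,47,59,83$
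the group comes from a non-symplectic automorphism, and the two singular fibres
of the quotient are rational surfaces.
\end{abstract}

\section{Introduction}

The first Calabi-Yau threefolds without a lifting to characteristic zero were
found by Hirokado \cite{Hi} and Schr\"oer \cite{Schr}, in characteristics $2$
and $3$. Cynk and van Straten \cite{CvS} showed that small resolutions of rigid
nodal threefolds give more. They obtained a projective example in characteristic
$3$, and algebraic spaces for several larger primes; see also Schoen
\cite{Scho}. Cynk and Sch\"utt \cite{CS} then found algebraic spaces for all
$p<100$ other than $53$ and $83$. Projective examples have been much harder to
find. The first for $p>3$ is the recent one of Burek, Chmiel, Cynk and Oczko
\cite{BCCO} in characteristic $5$.

By a Calabi-Yau threefold we mean a smooth proper threefold with trivial
canonical bundle and $H^1(\cO)=H^2(\cO)=0$. We prove the following.

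\begin{theorem}\label{main}
Let $p$ be a prime with $5\le p\le 61$ or $p=83$, and let $k=\overline{\F}_p$.
There is a simply connected projective Calabi-Yau threefold $Y$ over $k$ with
$b_3(Y)=0$. It has no lifting to characteristic zero, not even a formal one over
a ramified base, and no lifting to $W_2(k)$.
\end{theorem}

Thus projective non-liftable Calabi-Yau threefolds exist in every characteristic
up to $61$, and in both characteristics missed in \cite{CS}. We do not settle
whether they exist for infinitely many primes, a question raised in
\cite[\S7]{GK}. The first prime left open is $67$.

Our starting point is Schr\"oer's. The Moret-Bailly pencil \cite{MB} gives a
smooth family of supersingular K3 surfaces over $\mathbb{P}^1$ whose total space
has canonical bundle $\cO(p-3)$. Like Ekedahl \cite{Ek}, we study it through the
periods of Ogus. We divide the pencil by a cyclic group of order $(p\pm1)/2$,
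defined by an isometry of the Picard lattice. The ramification then cancels the
canonical class, and the problem is to fill in the two special fibres so that
the threefold is smooth and projective.

For the order $(p+1)/2$ the group acts non-symplectically on these fibres. We
replace them by rational surfaces, using the relation between K3 surfaces and
Arnold's singularities $E_{12},E_{13},E_{14}$ found by Pinkham \cite{Pi} and by
Dolgachev and Nikulin. For the order $(p-1)/2$ the group is generated by a
Coxeter element, and the fibres acquire rational double points.

\section{Generalities on Supersingular K3 Surfaces}

Throughout, $p\ge5$ and $k=\overline{\F}_p$. A \emph{root} is a vector of square
$-2$. Root lattices are negative definite, but we drop the sign when computing
in coordinates.

A supersingular K3 lattice of Artin invariant $\sigma$ is an even lattice $N$ of
signature $(1,21)$ with $V=N^\vee/N\cong\F_p^{2\sigma}$. The quadratic form
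$y\mapsto py^2$ on $V$ is non-split. We only need $\sigma\le2$. Let $\cM$ be the
variety of maximal isotropic subspaces $\Lambda\subset V\otimes k$. It consists
of two points if $\sigma=1$ and of two projective lines if $\sigma=2$. The
components are exchanged by $\varphi=\mathrm{id}\otimes\mathrm{Frob}$. For
$\tau\in\cM$ put
\[N_\tau=\{y\in N^\vee:\ (y\bmod N)\in\Lambda_\tau\}.\]
For $H\in N$ with $H^2>0$, let $\cM_H$ be the open set of those $\tau$ for which
no root of $N_\tau$ is orthogonal to $H$. We use the crystalline Torelli theorem
in the following form; see \cite{Og1,Og2} and the survey \cite{Li}.

\begin{theorem}[Ogus]\label{ogus}
1) $\cM_H$ is a fine moduli scheme for K3 surfaces $S$ with an isometric
embedding $N\to\Pic S$ that makes $H$ ample. The fibre over $\tau$ of the
universal family $\cS_H$ has Picard lattice $N_\tau$.

2) The Chern class map from $V\otimes\cO=(pN^\vee/pN)\otimes\cO$ to the relative
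de Rham cohomology $H^2_{dR}$ has kernel $\varphi\Lambda$. It maps $\Lambda$ onto
the line bundle of relative $2$-forms.
\end{theorem}

An isometry of $N$ that fixes $H$ therefore acts on $\cS_H$. If $H$ and $H'$ lie
in the same Weyl chamber of $N$, then $\cS_H$ and $\cS_{H'}$ have the same
generic fibres.

\begin{corollary}\label{hodge}
Let $\sigma=2$ and let $P$ be a component of $\cM$.

1) The bundle of relative $2$-forms is the restriction of
$\lambda=\Lambda/(\Lambda\cap\varphi\Lambda)$, which has degree $p-1$ on $P$.

2) No class $y\in N_\tau\setminus N$ extends to the first order neighbourhood of
the fibre over $\tau$.
\end{corollary}

\begin{proof}
The isotropic quadric is $\mathbb{P}^1\times\mathbb{P}^1$, and $\Lambda$ and
$\varphi\Lambda$ run through its two rulings. So $\Lambda\cong\cO(-1)^2$ and
$\Lambda\cap\varphi\Lambda\cong\cO(-1-p)$, which gives 1).

In 2) the lattice $N_\tau=N+\Z y$ has Artin invariant $1$, so its moduli scheme
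is reduced of dimension zero. If $y$ extended, the first order deformation along
$P$ would be trivial. This is impossible in a universal family.
\end{proof}

We obtain actions on $P$ from Kneser's neighbour construction. Let $N_0$ have
Artin invariant $1$. Let $g$ be an isometry of $N_0$ of order prime to $p$, with
eigenvalues $b^{\pm1}$ on $N_0^\vee/N_0$. Let $R\subset N_0$ be a primitive
$g$-stable root lattice of determinant prime to $p$. Call $v\in R$
\emph{regular} if $p\nmid v\cdot\alpha$ for every root $\alpha\in R$.

\begin{proposition}\label{neighbour}
Let $v\in R$ be regular, with $v^2\equiv0$ and $gv\equiv av$ modulo $p$. Put
\[N=\{y\in N_0:\ y\cdot v\equiv0\bmod p\}.\]

1) $N$ is $g$-stable of Artin invariant $2$. We have $V=V'\oplus V''$, where
$V'$ is a hyperbolic plane on which $g$ has eigenvalues $a^{\pm1}$, and
$V''=N_0^\vee/N_0$ is anisotropic.

2) The two isotropic lines of $V'$ define $N_0$ and a second overlattice
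$N_\infty$ of $N$. Each component $P$ of $\cM$ has a coordinate $z$ for which
these are the lattices at $z=0$ and $z=\infty$, and $g$ multiplies $z$ by one of
the numbers $a^{\pm1}b^{\pm1}$.

3) $R_\infty=N_\infty\cap(R\otimes\Q)$ lies in the genus of $R$. No root of $R$
or of $R_\infty$ lies in $N$.
\end{proposition}

\begin{proof}
Nothing changes away from $p$. Over $\Z_p$ the lattice $R$ is a unimodular
summand of $N_0$, and it splits off a hyperbolic plane $\langle e,e'\rangle$
with $e'\equiv v$. This plane is replaced by $\langle pe,e'\rangle$ in $N$, and
by $\langle pe,e'/p\rangle$ in $N_\infty$. This proves 1) and the claim on the
genus. The lattice $N\cap(R\otimes\Q)$ has no roots because $v$ is regular.

For 2), take hyperbolic bases $e_0,e_\infty$ of $V'$ and $f_0,f_\infty$ of
$V''\otimes k$. They consist of eigenvectors. Up to exchanging $f_0$ and
$f_\infty$, the planes in $P$ are
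$\langle e_0+zf_\infty,\ f_0-ze_\infty\rangle$.
\end{proof}

\section{Smoothing Rational Double Points}

Let $F(\xi_1,\xi_2,\xi_3)$ be the quasi-homogeneous equation of a rational
double point of type $R$, with Coxeter number $h<p$. Normalise the weights so
that $F$ has weight $h$. The Jacobian algebra has a monomial basis $m_i$ of
weights $h-d_i$, where the $d_i$ are the degrees of the basic invariants $I_i$
of the Weyl group. Only the monomial $1$ has $d_i=h$.

We recall the theory of simultaneous resolution \cite{Ar1,Sl,SB1,SB2}. For a
suitable choice of the $I_i$, simultaneous minimal resolutions of the versal
deformation $F+\sum a_im_i$ are represented by the Weyl cover
\[a_i=I_i(u),\qquad u\in R\otimes k.\]
Over the hyperplane $\alpha\cdot u=0$, the positive root $\alpha$ survives as an
effective exceptional divisor. The fibre over $u$ is smooth exactly when $u$
lies on none of these hyperplanes.

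\begin{proposition}\label{initial}
Give $z$ weight $1$. Let $\Phi\in k[[\xi,z]]$ have only terms of weight at least
$h$, and suppose that its part $\Phi_h$ of weight $h$ satisfies
$\Phi_h(\xi,0)=F$. Assume that $\Phi=0$ is a local equation of a family of
surfaces over $k[[z]]$ with a simultaneous minimal resolution, on which no root
of $R$ extends to a line bundle modulo $z^2$. Then the affine surface
$\Phi_h(\xi,1)=0$ is smooth.
\end{proposition}

\begin{proof}
Remove the terms of $\Phi-F$ that lie in the Jacobian ideal of $F$, by induction
on the weight and then on the power of $z$. The resulting change of coordinates
over $k[[z]]$ does not lower weights, and brings $\Phi$ to the form
$F+\sum a_i(z)m_i$. It changes $\Phi_h$ by a homogeneous polynomial automorphism
fixing $z$. So we may assume that $\Phi$ has this form.

The simultaneous resolution gives $a_i(z)=I_i(u(z))$ with
$u(z)=u_1z+u_2z^2+\cdots$. Hence
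\[\Phi_h(\xi,1)=F+\sum I_i(u_1)m_i.\]
If $\alpha\cdot u_1=0$ for a root $\alpha$, then $u(z)$ lies in the hyperplane of
$\alpha$ modulo $z^2$, and $\alpha$ extends modulo $z^2$. So $u_1$ lies on no
root hyperplane, and the surface is smooth.
\end{proof}

\section{Quotients of Pencils}

Let $N$ have Artin invariant $2$. Let $G=\langle g\rangle$ be a group of
isometries of order $m\ge2$ prime to $p$, acting faithfully on a component $P$
of $\cM$ with fixed points $0$ and $\infty$. Put $M=N^G$ and $C=P/G$, with
coordinate $t=z^m$.

Fix $L\in M$ with $L^2>0$ that is orthogonal to no root of $N$. The quotient of
the generic fibre of $\cS_L$ by $G$ is a K3 surface $Y_\eta$ over $k(t)$. Taking
norms shows that every class in $mM$ descends to $Y_\eta$.

By a \emph{good model} at $0$ or $\infty$ we mean a regular flat projective
model of $Y_\eta$ over the completed local ring of $C$, such that
\begin{itemize}
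\item its special fibre is integral, and birational to a K3 surface or to
$\mathbb{P}^2$;
\item the extension of $mL$ is relatively ample.
\end{itemize}
Line bundles on $Y_\eta$ extend uniquely to a good model, so its canonical
bundle is trivial. A generator pulls back to a rational section of
$\lambda\otimes\Omega_P$ near the fixed point. We call the order $\kappa$ of
this section the \emph{exponent} of the model.

\begin{theorem}\label{haupt}
Assume that:

1) For $\tau\ne0,\infty$, no root of $N_\tau$ is orthogonal to $M$.

2) There are good models at $0$ and $\infty$ with $\kappa_0+\kappa_\infty=p-3$.

Then $Y_\eta$ is the generic fibre of a morphism $\pi:Y\to C$, where $Y$ is a
simply connected projective Calabi-Yau threefold with $b_3(Y)=0$.
\end{theorem}

\begin{proof}
All $N_\tau$ lie in $N^\vee$, whose root hyperplanes are locally finite in the
positive cone. So we can choose $H\in M$, as close as we like to the ray of $L$,
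such that every root orthogonal to $H$ is orthogonal to $M$. Then $H$ lies in
the chamber of $L$ and is ample on both good models. By 1), the family $\cS_H$
is defined over all of $P^\circ=P\setminus\{0,\infty\}$. The group $G$ acts
freely there, and the quotient $Y^\circ$ is smooth and projective over
$P^\circ/G$.

A polarised model is determined by lattices in the spaces $H^0(Y_\eta,nmH)$, and
lattices over a completed discrete valuation ring descend to the ring itself.
Thus $Y^\circ$ and the two good models glue to a smooth threefold $\pi:Y\to C$
on which $mH$ is relatively ample. In particular $Y$ is projective.

All fibres are integral, so $\omega_Y$ is the pull-back of a line bundle on $C$.
On $P$ this bundle becomes
$\lambda\otimes\Omega_P(-\kappa_0[0]-\kappa_\infty[\infty])$, which has degree
$0$ by Corollary \ref{hodge}. So $\omega_Y$ is trivial. Every fibre has
$h^0(\cO)=h^2(\cO)=1$ and $\chi(\cO)=2$, whence $R^1\pi_*\cO_Y=0$. This gives
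$H^1(\cO_Y)=0$, and $H^2(\cO_Y)=0$ follows by duality. As the fibres are
reduced, the homotopy exact sequence shows that $Y$ is simply connected.

Finally consider the exact sequence of $\ell$-adic cohomology
\[H^3_c(Y^\circ)\longrightarrow H^3(Y)\longrightarrow
H^3(Y_0)\oplus H^3(Y_\infty).\]
The marking trivialises the second cohomology of the fibres of $\cS_H$. So the
left term is a summand of $H^1_c(P^\circ)\otimes N\otimes\Q_\ell(-1)$, which has
weight $2$. Each of $Y_0,Y_\infty$ shares a dense open set with a smooth
projective surface having $b_3=0$. The group $H^3_c$ of this open set is a
quotient of $H^2$ of a curve, and it surjects onto $H^3$ of the fibre. So the
right term has weight $2$ as well. But $H^3(Y)$ is pure of weight $3$, so it
vanishes.
\end{proof}

\begin{corollary}\label{nolift}
The threefold $Y$ has no formal lifting to characteristic zero. If
$\dim V^G=2$, it has no lifting to $W_2(k)$ either.
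\end{corollary}

\begin{proof}
The first claim is Hirokado's argument \cite{Hi}. Since $H^2(\cO_Y)=0$, all line
bundles lift, so a formal lifting over a complete discrete valuation ring is
projective. Its canonical bundle is trivial because $H^1(\cO_Y)=0$. A generic
fibre of characteristic zero would then have $b_3\ge2$, contradicting
$b_3(Y)=0$.

Now suppose that $Y$ lifts to $W_2(k)$. Let $S$ be a general fibre of $\pi$,
with period $\Lambda$. As $H^1(\cO_Y(S))=0$, the surface $S$ lifts as a divisor
$\tilde S$. The classes in $mM$ come from $Y$, so they lift to $\tilde S$. Hence
a $2$-form $\omega$ on $\tilde S$ satisfies
\[\omega^2=0,\qquad \omega\cdot M=0
\qquad\text{in } H^2_{dR}(\tilde S)=H^2_{crys}(S/W_2).\]

The plane $V^G\otimes k$ contains only two isotropic lines. So for general $S$
it meets neither $\Lambda$ nor $\varphi\Lambda$. Let $\bar\mu$ span its
intersection with $\Lambda+\varphi\Lambda$. The isotropic vectors of
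$\Lambda+\varphi\Lambda$ form the set $\Lambda\cup\varphi\Lambda$, so $\bar\mu$
is not isotropic. Lift it to $\mu\in(pN^\vee)^G\otimes W\subset M\otimes W$.
Then $\mu^2$ has valuation exactly $1$.

By Theorem \ref{ogus} we can choose $\omega\equiv\mu$ modulo $p$. But then
$\mu^2\equiv(\mu-\omega)^2\equiv0$ modulo $p^2$, a contradiction.
\end{proof}

\section{Examples from Non-symplectic Automorphisms}

In this section $p=2m-1$. Let $S$ be the elliptic K3 surface over the $s$-line
given in the following table.
\[\begin{array}{c|c|l|c|c|c}
p&m&\text{equation}&(w_s,w_x,w_y)&d&R\\\hline
83&42&y^2=x^3+s^7+1&(6,14,21)&42&E_8\\
59&30&y^2=x^3+s^5x+1&(4,10,15)&30&E_7\\
47&24&y^2=x^3+s^8+1&(3,8,12)&24&E_6\\
43&22&y^2=x^3+s^5x+s^2&(4,10,15)&30&E_7
\end{array}\]
The last monomial of each equation has weight $d-m$, and the others have weight
$d$. The Weierstrass model has a singular point of type $R$ over $s=\infty$. For
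$p=43$ it also has an $A_2$ point over $s=0$. There are no other singularities.

Let $\zeta$ be a primitive $m$-th root of unity, and let $g$ multiply each
coordinate of weight $w$ by $\zeta^{-w}$. Since $w_y-w_x-w_s=1$, it multiplies
$\omega=ds\wedge dx/y$ by $\zeta$. It fixes the zero section $O$, the fibre
class $E$, and every class in $R$. The last point needs checking only for $E_6$,
where it holds because the two branches $y/s^4=\pm1$ at infinity are preserved.

\begin{proposition}
$S$ is supersingular of Artin invariant $1$, and $g$ has eigenvalues
$\zeta^{\pm1}$ on the discriminant group of $N_0=\Pic S$.
\end{proposition}

\begin{proof}
The argument is standard; compare \cite{Ja}. The characteristic polynomial of
$g$ on $H^2_{crys}(S/W)$ is rational. The orthogonal complement of $O$, $E$ and
$R$ has rank at most $14$, while $[\Q(\mu_m):\Q]\ge8$. So the eigenvalues
$\zeta^{\pm1}$ are simple.

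As $p\equiv-1$ modulo $m$, Frobenius exchanges the two eigenlines. Their sum
thus has a single slope, which is $1$ by duality. Its complement is unimodular
of rank $20$ and of Hodge type $(1,1)$, so Frobenius acts there as $p$ times a
bijection. All slopes are therefore $1$, and the elliptic surface $S$ has Picard
number $22$ by \cite{Ar2}.

By \cite{Og1}, $\Pic S\otimes\Z_p$ is the part of $H^2_{crys}$ on which
Frobenius equals $p$. It contains a unimodular lattice of rank $20$, so
$\sigma=1$. The eigenvalues are given by part 2) of Theorem \ref{ogus}.
\end{proof}

We choose $v\in R$ as follows, in Bourbaki's coordinates for
$E_6\subset E_7\subset E_8$. Here $\theta$ is the highest root.
\[\begin{array}{c|l|c|c}
p&v&v^2&v\cdot\theta\\\hline
83&(0,1,2,3,4,5,6,65)&52\cdot83&71\\
59&(0,1,2,3,4,6,-12,12)&6\cdot59&24\\
47&(0,1,2,3,5,-9,-9,9)&6\cdot47&19\\
43&(0,1,2,3,4,6,-15,15)&12\cdot43&30
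\end{array}\]
Each $v$ is positive on the simple roots and has $v\cdot\theta<p$, so it is
regular. Apply Proposition \ref{neighbour} with $a=1$ and $b=\zeta$, and let $P$
be the component containing the period of $S$. The group $G$ acts faithfully on
$P$, and $V^G=V'$.

Condition 1) of Theorem \ref{haupt} holds. Indeed, a vector of $N_\tau$
orthogonal to $M$ maps to an isotropic vector of $V''$, hence to zero. So it
lies in $N\subset\Pic S$. It is orthogonal to the invariant ample classes of
$S$, and therefore is not a root. It remains to find the good models.

\subsection{Calabi-Yau threefolds in characteristics 47, 59 and 83.}
\label{three}

Put $L=O+3E$. This class is ample on the Weierstrass model. So the roots of
$N_0$ orthogonal to $L$ are those of $R$, and none of them lies in $N$.

Choose an invariant class $H\in N$ that is ample on $S$ and close to the ray of
$L$, and consider $\cS_H$ over $k[[z]]$. By Corollary \ref{hodge}, a root of $R$
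has a non-zero first order obstruction in $H^2(\cO_S)\otimes(z)/(z^2)$. This
obstruction is invariant. So $g$ multiplies $z$ by $\zeta$, as it does $\omega$.

Since $O,E\in N$, the family has a Weierstrass model
\[y^2=x^3+A(s,z)x+B(s,z),\qquad \deg_sA\le8,\quad\deg_sB\le12.\]
The order of $G$ is prime to $p$, so we can take for $s,x,y$ eigenvectors
lifting the given coordinates. If $z^j$ times a monomial in $s,x$ of weight $w$
occurs in the equation, then equivariance gives
\[j-w+d\equiv0\pmod m.\]
In all four rows of the table $w\le12w_s<d+m$. Hence $j-w+d$ is a
\emph{non-negative} multiple of $m$.

Now pass to the invariant coordinates
\[s'=z^{w_s}s,\qquad x'=z^{w_x}x,\qquad y'=z^{w_y}y,\]
and multiply the equation by $z^d$. The factor $z^j$ becomes $z^{j-w+d}$, a
power of $t=z^m$. We obtain a Weierstrass model $X$ of $Y_\eta$ over $k[[t]]$,
on which $L$ is relatively ample. For $p=83$ its equation is
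\[y'^2=x'^3+s'^7+(\text{terms of weight}>42)+t(1+\cdots),\]
where the dots lie in the ideal $(s',x',t)$. The other two cases are alike, with
$s'^5x'$ or $s'^8$ in place of $s'^7$ and $d$ in place of $42$.

We claim that $X$ is regular. The special fibre $X_0$ is smooth along the zero
section. Over $s'=0$ it is the cubic $y'^2=x'^3$, so there it can be singular
only at the origin. At that point $X$ is regular, thanks to the term $t$.

For the chart $s'\ne0$, use the coordinates $\xi=(1/s,\ x/s^4,\ y/s^6)$ on the
original family. Give them the weights $(w_s,\ 4w_s-w_x,\ 6w_s-w_y)$, namely
\[(6,10,15)\ \text{for }E_8,\qquad(4,6,9)\ \text{for }E_7,\qquad
(3,4,6)\ \text{for }E_6.\]
These are the weights of Section 3, with $h=12w_s-d$. In the equation
$\Phi(\xi,z)$ of the family, the term considered above has weight $h+(j-w+d)$.
So $\Phi$ has no terms of weight less than $h$, and this chart of $X_0$ is
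exactly the surface $\Phi_h(\xi,1)=0$. It is smooth by Corollary \ref{hodge} and
Proposition \ref{initial}. This proves the claim.

The equation of $X_0$ is not minimal at $s'=0$. Dividing its two coefficients by
$s'^4$ and $s'^6$ leaves a minimal equation of a rational elliptic surface. So
$X$ is a good model. Its exponent is $m-2$, because
\[\frac{ds'\wedge dx'}{y'}\wedge dt=m\,z^{m-2}\,\frac{ds\wedge dx}{y}\wedge dz.\]

We turn to the point $\infty$. The lattice $R$ is alone in its genus, and every
automorphism of $R^\vee/R$ is $\pm1$. So there is an isometry $R\to R_\infty$
inducing the identity on the common discriminant group. Extended by the identity
on $R^\perp$, it gives an isometry $\psi:N_0\to N_\infty$ that commutes with $g$
and fixes $O$, $E$ and $L$.

Consider the family polarised by $p\psi(H)$, which is again close to the ray of
$L$. Its fibre over $\infty$, marked through $\psi$, is one of the two
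$N_0$-marked surfaces with $H$ ample. These are $S$ and its Frobenius twist.
Since $S$ is defined over $\F_p$ and the twist of $g$ is $g^{-1}$, in either
case the fibre is $S$, with the same elliptic fibration and the same group. No
root of $R_\infty$ lies in $N$, so the construction above applies again.

Thus $\kappa_0+\kappa_\infty=2m-4=p-3$. Theorem \ref{haupt} and Corollary
\ref{nolift} now prove Theorem \ref{main} for $p=47,59,83$.

\begin{remark}
The singular points of $X_0$ are of types $E_{14},E_{13},E_{12}$ respectively.
They are not rational double points, and not even log canonical. Their Milnor
numbers give a check on the construction: the Euler number of $Y$ is
$2(24-\mu)=20,22,24$. This agrees with $b_3=0$ and with
$b_2=1+\operatorname{rank}M=9,10,11$.
\end{remark}

\subsection{A Calabi-Yau threefold in characteristic 43.}

Here the two exceptional curves over the $A_2$ point are orthogonal to $v$, so
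their classes lie in $N$. Let $Z$ be their sum, and put $L=n(O+3E)-Z$ with
$n\gg0$. This class is invariant, and the roots of $N_0$ orthogonal to it are
again those of $R$.

The two curves deform with $S$. So the Weierstrass family over $k[[z]]$ has a
$G$-stable section of $A_2$ points. We move it to $s=x=y=0$ by an equivariant
translation. This adds a term in $x^2$, which does not affect the estimates of
Section \ref{three}. Rescaling as before, we get a model $X$ with rational
special fibre that is regular outside this section.

Along the section the equation of $X$ is
\[y'^2=q(s',x')+c(s',x')+(\text{terms of degree}\ge4),\]
with a quadratic form $q$ and a cubic form $c$ over $k[[t]]$. Every monomial of
degree $2$ or $3$ other than $x'^3$ has weight less than $30$. So $q\equiv0$ and
$c\equiv x'^3$ modulo $t$. The coefficient of $s'^2$ is $\varepsilon t$ with
$\varepsilon$ a unit. The form $q$ is degenerate, as the generic singularity is
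of type $A_2$. Hence $q=\varepsilon tr^2$, where $r=s'+\beta x'$ and
$\beta\in k[[t]]$.

Blow up the section. The exceptional locus over $t=0$ is a curve, covered by the
two charts
\[y_1^2=\varepsilon tr_1^2+x'(1+\cdots),\qquad
y_2^2=\varepsilon t+r(\cdots),\]
where the dots in the first chart lie in the ideal $(t,x')$. Both charts are
regular along this curve. The blow-up is crepant, since its centre is a curve of
double points. The special fibre stays integral, and $L$ is relatively ample. So
we have a good model of exponent $m-2$.

The isometry $\psi$ fixes $Z$, so the same holds at $\infty$. This proves
Theorem \ref{main} for $p=43$.

\section{Examples from Coxeter Elements}

For the remaining primes we write $p=2h+1$ and choose a root lattice $R$ with
Coxeter number $h$.
\[\begin{array}{c|ccccccccccccc}
p&5&7&11&13&17&19&23&29&31&37&41&53&61\\\hline
R&A_1^2&A_2&A_4&D_4&D_5&A_8&A_{10}&D_8&A_{14}&E_7&D_{11}&D_{14}&E_8
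\end{array}\]
Let $U$ be the hyperbolic plane. Let $Q$ be a maximal order in the quaternion
algebra ramified at $p$ and $\infty$, with minus twice its norm form. Then
$N_0=U\oplus E_8^2\oplus Q$ has Artin invariant $1$. Each $R$ in the table
embeds primitively in $U\oplus E_8^2\cong U\oplus D_{16}^+$.

Let $g$ be a Coxeter element of $R$, acting on $N_0$. Choose $a\in\F_p^*$ of
order $h$, and let $v\in R$ be an eigenvector modulo $p$ with eigenvalue $a$.
For $p\ge7$, all basic invariants of degree less than $h$ vanish at $v$, and so
the last one does not. Thus $v^2\equiv0$. Moreover the fibre of the versal
family over $v$ is the smooth surface $F+\text{const}=0$, so $v$ is regular. For
$p=5$ we take $v=\alpha_1+2\alpha_2$, which has the same two properties.

Apply Proposition \ref{neighbour} with $b=1$. The group $G$ has order $m=h$ and
acts faithfully on $P$. We have $M=R^\perp$ and $V^G=V''$. A root of $N_\tau$
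orthogonal to $M$ does not lie in $N$, so it spans an isotropic line of $V'$.
This forces $\tau=0$ or $\infty$, and condition 1) of Theorem \ref{haupt} holds.

\subsection{The lattice at infinity.}

\begin{proposition}\label{same}
In every case of the table, $R_\infty\cong R$.
\end{proposition}

\begin{proof}
The lattices of rank at most $8$ in the table are alone in their genera
\cite{CSl}.

Let $p=19,23,41$ or $53$. In type $A$ put $n=h$ and view $R$ inside $I=\Z^n$. In
type $D$ put $n=h/2$ and view $R$ as the even sublattice of $I\oplus\Z$. Then
$g$ acts on $I$ by a cyclic shift, with one change of sign in type $D$. We may
take $v\equiv(1,a,\dots,a^{n-1})$, whose entries run through the non-zero
squares modulo $p$, up to sign. So there is a vector $w\in I$, congruent to $v$,
whose entries have the following absolute values.
\[\begin{array}{c|l}
19&1,2,3,4,5,6,7,10,11\\
23&1,2,3,4,5,6,7,8,9,10,12\\
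41&1,2,4,5,8,9,10,18,21,25\\
53&1,4,6,7,9,10,11,13,15,16,17,25,29
\end{array}\]
In each row $w^2=p^2$, so $w/p$ is a unit vector in the neighbour $I_\infty$ of
$I$ along $v$. The vectors $g^iw/p$ with $0\le i<n$ are distinct up to sign, so
they form an orthonormal basis of $I_\infty$. As $g$ acts on this basis in the
same way as on the standard one, $R_\infty\cong R$.

For $p=31$, take
\[w=(1,9,-12,16,-11,-6,8,10,-3,4,-26,14,2,-13,7)\in A_{14}.\]
Its entries are the powers of $9$ modulo $31$, so we may take $v=w$. One finds
$w^2=2\cdot31^2$, $w\cdot gw=-31^2$, and $w\cdot g^iw=0$ for $2\le i\le7$. So
the vectors $g^iw/31$ span a copy of $A_{14}$ in $R_\infty$. The determinants
agree, so this copy is all of $R_\infty$.
\end{proof}

\subsection{Calabi-Yau threefolds in the remaining characteristics.}

Choose $L\in M$ with $L^2>0$ so general that every root of $N^\vee$ orthogonal
to $L$ is orthogonal to $M$. By Proposition \ref{same} the points $0$ and
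$\infty$ behave alike, and we treat $0$.

Choose $H\in N$ close to the ray of $L$ with $0\in\cM_H$. Consider $\cS_H$ over
$k[[z]]$, with special fibre $S$. The class $L$ is nef and big on $S$. Its
section ring defines a flat family $\bar\cS$, whose special fibre $\bar S$ has
rational double points of type $R$. The action of $G$ on the generic fibre gives
birational self-maps of $\cS_H$. They are isomorphisms in codimension one, since
the canonical bundle is trivial. So $G$ acts regularly on $\bar\cS$.

We claim that $G$ acts trivially on $\bar S$. The induced automorphism of $S$
fixes $M$, because these classes come from $\bar\cS$. The lattice $N_0$ is
unimodular at the primes dividing $\det R$, so the automorphism also acts
trivially on $R^\vee/R$. It permutes the exceptional curves, and symmetries of
our Dynkin diagrams act faithfully on $R^\vee/R$. Hence it acts trivially on
$\Pic S$, and it is the identity by Theorem \ref{ogus}.

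It follows that $X=\bar\cS/G$ has special fibre $\bar S$, and that $\bar\cS$ is
its base change under $t=z^h$. At a singular point of $\bar S$, write the
equation of $X$ as $F(\xi)+t\Psi(\xi,t)=0$. The equation of $\bar\cS$ then has
\[\Phi_h=F+\Psi(0,0)\,z^h.\]
Corollary \ref{hodge} and Proposition \ref{initial} give $\Psi(0,0)\ne0$. So $X$
is regular, and it is a good model of exponent $h-1$.

Thus $\kappa_0+\kappa_\infty=2h-2=p-3$. Theorem \ref{haupt} and Corollary
\ref{nolift} apply, and the proof of Theorem \ref{main} is complete.

\begin{remark}
Isometries of finite order of a lattice of rank $22$ have bounded order, so this
method can reach only finitely many primes. It comes close for $p=71$. There the
surface $y^2=x^3+s^7+s$ has an automorphism of order $36$, but the rescaling of
Section \ref{three} leaves a singular point of type $y^2=x^3+st$, which has no
crepant resolution.
\end{remark}

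\begin{thebibliography}{99}
\bibitem{Ar1} M. Artin, \emph{Algebraic construction of Brieskorn's
resolutions}, J. Algebra 29 (1974).
\bibitem{Ar2} M. Artin, \emph{Supersingular K3 surfaces}, Ann. Sci. \'Ecole
Norm. Sup. 7 (1974).
\bibitem{BCCO} D. Burek, T. Chmiel, S. Cynk, M. Oczko, \emph{A projective
Calabi-Yau threefold in characteristic 5 non-liftable to characteristic 0},
arXiv:2611.15943.
\bibitem{CSl} J. H. Conway, N. J. A. Sloane, \emph{Sphere Packings, Lattices and
Groups}, Springer.
\bibitem{CS} S. Cynk, M. Sch\"utt, \emph{Non-liftable Calabi-Yau spaces}, Ark.
Mat. 50 (2012), 23--40.
\bibitem{CvS} S. Cynk, D. van Straten, \emph{Small resolutions and non-liftable
Calabi-Yau threefolds}, Manuscripta Math. 130 (2009), 233--249.
\bibitem{Ek} T. Ekedahl, \emph{On non-liftable Calabi-Yau threefolds},
arXiv:math/0306435.
\bibitem{GK} G. van der Geer, T. Katsura, \emph{On the height of Calabi-Yau
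varieties in positive characteristic}, arXiv:math/0302023.
\bibitem{Hi} M. Hirokado, \emph{A non-liftable Calabi-Yau threefold in
characteristic 3}, Tohoku Math. J. 51 (1999), 479--487.
\bibitem{Ja} J. Jang, \emph{The non-symplectic index of supersingular K3
surfaces}, arXiv:1702.02290.
\bibitem{Li} C. Liedtke, \emph{Lectures on supersingular K3 surfaces and the
crystalline Torelli theorem}, arXiv:1403.2538.
\bibitem{MB} L. Moret-Bailly, \emph{Familles de courbes et de vari\'et\'es
ab\'eliennes sur $\mathbb{P}^1$}, Ast\'erisque 86 (1981).
\bibitem{Og1} A. Ogus, \emph{Supersingular K3 crystals}, Ast\'erisque 64 (1979).
\bibitem{Og2} A. Ogus, \emph{A crystalline Torelli theorem for supersingular K3
surfaces}, in: Arithmetic and Geometry II, Progr. Math. 36 (1983).
\bibitem{Pi} H. Pinkham, \emph{Singularit\'es exceptionnelles, la dualit\'e
\'etrange d'Arnold et les surfaces K-3}, C. R. Acad. Sci. Paris 284 (1977).
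\bibitem{Scho} C. Schoen, \emph{Desingularized fiber products of semi-stable
elliptic surfaces with vanishing third Betti number}, arXiv:0804.1078.
\bibitem{Schr} S. Schr\"oer, \emph{Some Calabi-Yau threefolds with obstructed
deformations over the Witt vectors}, Compos. Math. 140 (2004), 1579--1592.
\bibitem{SB1} N. I. Shepherd-Barron, \emph{On simple groups and simple
singularities}, Israel J. Math. 123 (2001).
\bibitem{SB2} N. I. Shepherd-Barron, \emph{Weyl group covers for Brieskorn's
resolutions in all characteristics and the integral cohomology of $G/P$},
arXiv:1711.10439.
\bibitem{Sl} P. Slodowy, \emph{Simple Singularities and Simple Algebraic
Groups}, Lecture Notes in Math. 815 (1980).
\end{thebibliography}

\end{document}
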